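\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hd}[1]{\par\medskip\noindent\textbf{#1}\ }
\title{THE OPTIMAL DIFFERENTIABLE SPHERE THEOREM FOR SUBMANIFOLDS OF LARGE DIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the topological sphere theorem of Shiohama and Xu holds in the smooth category, with the same optimal pinching function, in all sufficiently large dimensions $n$ and every codimension. This follows from a classification. For $k\le n/2$, a closed $n$-manifold can be immersed in a Euclidean space with $S<n^2H^2/(n-k)$ if and only if it bounds a smooth handlebody whose handles have index less than $k$. In particular, no exotic $n$-sphere can be immersed with scalar curvature greater than $n(n-2)H^2$. The proof uses Ricci flow with surgeries along the necks $\R^j\times S^{n-j}$ for all $j<n/2$. Quotient necks are excluded by an entropy bound that comes from the immersion and survives the surgeries.
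\end{abstract}

\section*{1. Introduction}

Let $M^n$ be an immersed submanifold of the simply connected space form $F^{n+p}(c)$ of curvature $c\ge0$. We write $S$ for the squared length of its second fundamental form $h$, and $H=|\tr h|/n$ for its mean curvature. In 1973 Lawson and Simons \cite{LS} found that an upper bound for $S$ rules out stable currents, and so can force $M$ to be a topological sphere. Shiohama and Xu \cite{SX} obtained the optimal bound in terms of $H$, namely
$$\alpha(n,H,c)=nc+\frac{n^3}{2(n-1)}H^2-\frac{n(n-2)}{2(n-1)}\sqrt{n^2H^4+4(n-1)cH^2}.$$

\hd{Theorem A.}\emph{An oriented complete submanifold $M^n$ of $F^{n+p}(c)$ with $n\ge4$, $c\ge0$ and $\sup_M(S-\alpha(n,H,c))<0$ is homeomorphic to $S^n$.}\medskip

Stable currents carry no information on the smooth structure. Xu and Zhao \cite{XZ} brought the Ricci flow to this question, and Xu and Gu \cite{XG} proved the following theorem.

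\hd{Theorem B.}\emph{An oriented complete submanifold $M^n$ of $F^{n+p}(c)$ with $c\ge0$ and $\sup_M\big(S-\frac{n^2H^2}{n-1}-2c\big)<0$ is diffeomorphic to $S^n$.}\medskip

Andrews and Baker \cite{AB} reached the Euclidean case for $n\ge4$ by mean curvature flow. When $c>0$, the two theorems are far apart: at a point where $H=0$, Theorem A allows $S<nc$ and Theorem B only $S<2c$. Lei and Xu \cite{LX} raised the latter bound to the order $\sqrt n\,c$. Xu and his collaborators have conjectured a positive answer to the following problem (see \cite{XZ,LX}).

\hd{Problem 1.1.}\emph{Is the submanifold in Theorem A diffeomorphic to $S^n$?}\medskip

The Euclidean case of Theorem B is the first of a sequence of conditions $S<n^2H^2/(n-k)$, whose borderline examples are the cylinders $\R^k\times S^{n-k}$. Conditions of this kind are known to kill homology in the middle degrees \cite{OV,V}. For $k=2$, mean curvature flow with surgery determines the diffeomorphism type \cite{LN,LLN}.

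\hd{Problem 1.2.}\emph{Which closed manifolds can be immersed in a Euclidean space, of any dimension, with $S<n^2H^2/(n-k)$?}\medskip

We solve Problem 1.1, and Problem 1.2 for all $k\le n/2$, in large dimensions. A \emph{handlebody of index less than $k$} is a compact smooth $(n+1)$-manifold built from the empty set by attaching handles $D^j\times D^{n+1-j}$ with $j<k$. There is an absolute constant $n_0$ for which the following three theorems hold.

\hd{Theorem 1.1.}\emph{Let $n\ge n_0$, and let $k$ be a real number with $0<k\le n/2$. A closed $n$-manifold admits an immersion into some Euclidean space with
$$S<\frac{n^2H^2}{n-k}$$
if and only if it is diffeomorphic to the boundary of a handlebody of index less than $k$.}

\hd{Theorem 1.2.}\emph{Let $M^n$, $n\ge n_0$, be a closed submanifold of $F^{n+p}(c)$, $c\ge0$, with
$$S<nc+2nH^2.$$
Then $M$ bounds a handlebody of index less than $n/2$. If $M$ is a homotopy sphere, then it is diffeomorphic to $S^n$.}

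\hd{Theorem 1.3.}\emph{Let $M^n$, $n\ge n_0$, be an oriented complete submanifold of $F^{n+p}(c)$, $c\ge0$. If $\sup_M(S-\alpha(n,H,c))<0$, then $M$ is diffeomorphic to $S^n$.}\medskip

The hypothesis of Theorem 1.2 says that the scalar curvature exceeds $n(n-2)(c+H^2)$. Example 6.1 shows that the pinching conditions are optimal. Example 6.2 shows that exotic spheres appear just beyond Theorem 1.2.

\hd{Remark 1.1.}The constant $n_0$ does not depend on the codimension. It is large, and we have not computed it. This paper does not settle Problem 1.1 for $n<n_0$.\medskip

The proof has three parts. In Section 3 we replace $S$ by a convex function of the curvature tensor, whose ratio to the scalar curvature improves under the Ricci flow except at cylinders. Such a pointwise condition cannot distinguish a cylinder from its quotients. In Section 4 we therefore use the immersion a second time, to bound Perelman's entropy from below. In Section 5 we construct a flow with surgery that keeps both estimates. We do not cut out whole neck regions. We only punch holes in them at prescribed times, and the strong maximum principle then shows that the pinching improves nearby.

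Several ideas are borrowed. The entropy estimate refines Brendle's proof \cite{B3} of the logarithmic Sobolev inequality on submanifolds. The bending of a neck into a cap is Hamilton's \cite{Ha}. The use of a pointwise gradient estimate to detect necks follows Huisken and Sinestrari \cite{HS}. B\"ohm and Wilking have proposed quadratic cones that reach $S^{n/2}\times S^{n/2}$ as invariant sets in high dimensions (see \cite{Be}). The Ricci flows with surgery in \cite{Ha,B1,B2,BT} cut along necks $\R\times S^{n-1}$. For mean convex hypersurfaces, Sz\'ekelyhidi \cite{Sz} has recently constructed a flow with surgery through general cylindrical singularities, by a different method.

\section*{2. Notation and lemmas}

Matrices carry the Hilbert--Schmidt inner product. Algebraic curvature tensors carry the inner product $\langle R,R'\rangle=\frac14\sum R_{ijkl}R'_{ijkl}$, and $R_{1212}$ is a sectional curvature. We write $s$, $\Ric$, $Z$ and $W(R)$ for the scalar curvature, the Ricci tensor, its trace-free part and the Weyl part of $R$. For matrices $X,Y$ put
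$$(\mathring RX)_{jl}=\sum_{i,k}R_{ijkl}X_{ik},\qquad R[X,Y]=\langle\mathring RX,Y\rangle,\qquad R[X]=R[X,X].$$
The self-adjoint operator $\mathring R$ preserves the symmetric and the skew matrices. On skew matrices it is the usual curvature operator. The squares of its eigenvalues sum to $|R|^2$ on skew matrices and to $3|R|^2$ on symmetric ones.

For symmetric $A,B$ and skew $K$ define the curvature tensors
\begin{align*}
(A\wedge B)_{ijkl}&=\tfrac12(A_{ik}B_{jl}+A_{jl}B_{ik}-A_{il}B_{jk}-A_{jk}B_{il}),\\
(E_K)_{ijkl}&=\tfrac13(K_{ik}K_{jl}-K_{il}K_{jk}+2K_{ij}K_{kl}).
\end{align*}
Then $2\langle R,A\wedge B\rangle=R[A,B]$ and $2\langle R,E_K\rangle=R[K]$. Since $E_K$ is an orthogonal projection of $K\otimes K$, we have $2|E_K|\le|K|^2$. A Euclidean submanifold with shape operators $A_\alpha$ has $R=\sum A_\alpha\wedge A_\alpha$ and $s=n^2H^2-S$.

Let $\square=\partial_t-\Delta$. In moving orthonormal frames the Ricci flow gives $\square R=2Q(R)$, where
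$$Q(R)_{ijkl}=\sum_{p,q}\big(\tfrac12R_{ijpq}R_{klpq}+R_{ipkq}R_{jplq}-R_{iplq}R_{jpkq}\big).$$
Let $Q(R,R')$ be the associated symmetric bilinear map. The form $\langle Q(R,R'),R''\rangle$ is totally symmetric, and $\Ric(Q(R))=\mathring R\,\Ric$ (see \cite{BW}). Hence, for symmetric $U$,
\begin{equation}\label{ric}
4\langle Q(R,R'),U\wedge\id\rangle=R[\Ric',U]+R'[\Ric,U].
\end{equation}
Substitution in the definition of $Q$ gives, with $P=\frac12(AB+BA)$ and $K=\frac12[A,B]$,
\begin{equation}\label{QAB}
Q(A\wedge A,B\wedge B)=\langle A,B\rangle A\wedge B-A\wedge BAB-B\wedge ABA+P\wedge P+3E_K.
\end{equation}

\hd{Lemma 2.1.}\emph{If $A$ is symmetric and $|A|=1$, then $R[A]^2\le2|R|^2$ and
$$Q(R)[A]\le|\mathring RA|^2+|R|^2-\tfrac12R[A]^2.$$}

\hd{Proof.}Let $A=\mathrm{diag}(a_i)$. Cauchy's inequality gives $R[A]^2\le2\sum_{i<j}R_{ijij}^2$, which proves the first claim. From the Bianchi identity $R_{ijpq}=R_{ipjq}-R_{iqjp}$ we get
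$$Q(R)[A]-|\mathring RA|^2=\sum a_ia_j(R_{ijpq}^2-R_{ipjq}^2)=\tfrac14\sum c_{ijpq}R_{ijpq}^2,$$
where $c_{ijpq}=2(a_ia_j+a_pa_q)-(a_i+a_j)(a_p+a_q)$. We have $c_{ijij}\le0$, and $c_{ijiq}=-(a_i-a_j)(a_i-a_q)\le\frac12$.

For four distinct indices, say $1,2,3,4$, put $x=(R_{1234},R_{1342},R_{1423})$. Its entries sum to zero, so $x_l^2\le\frac23|x|^2$. Let $u_1=\frac12(a_1+a_2-a_3-a_4)$, and define $u_2,u_3$ in the same way from the other two pairings. Then $|u|\le1$, and the coefficient belonging to $x_l$ is $3u_l^2-|u|^2$. Moreover
$$\sum_l(3u_l^2-|u|^2)x_l^2=\sum_lu_l^2(3x_l^2-|x|^2)\le|x|^2.$$
Thus $\frac14\sum c_{ijpq}R_{ijpq}^2\le|R|^2-\sum_{i<j}R_{ijij}^2$, and the lemma follows.\hfill$\Box$

\hd{Lemma 2.2.}\emph{In every dimension, $\langle Q(R),R\rangle\le1.85\,|R|^3$.}

\hd{Proof.}Let $R$ maximize the left side subject to $|R|=1$. Then $Q(R)=\theta R$, where $\theta$ is the maximum. Suppose that $\theta\ge1.85$. Let $\lambda_a$ and $\mu_b$ be the eigenvalues of $\mathring R$ on skew and on symmetric matrices. The definition of $Q$ gives
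$$\theta=\tfrac32\sum\lambda_a^3+\tfrac12\sum\mu_b^3.$$
By Lemma 2.1, $\mu_b\le\sqrt2$ and $\theta\mu_b\le1+\mu_b^2/2$. Hence $\mu_b\le0.66$.

Next let $\omega_a$ be skew eigenvectors, orthonormal for $-\frac12\tr(XY)$. For this inner product $\|\mathrm{ad}\,\omega_a\|^2\le2$. Writing $Q(R)=R^2+R^\#$ as in \cite{BW}, we obtain
$$\theta\lambda_a=\lambda_a^2+\tfrac12\sum_{b,d}\lambda_b\lambda_d\langle[\omega_a,\omega_b],\omega_d\rangle^2\le\lambda_a^2+\sum_{b\ne a}\lambda_b^2=1.$$
So $\lambda_a\le0.55$, and $\theta\le\frac32(0.55+0.66)<1.85$, a contradiction.\hfill$\Box$\medskip

Perelman's entropy is defined, for $\tau>0$, by
$$\cW(g,u,\tau)=\int\Big[\tau(4|\nabla u|^2+su^2)-u^2\log u^2-\big(n+\tfrac n2\log4\pi\tau\big)u^2\Big].$$
Let $\nu(g)$ be its infimum over all $\tau$ and all $u$ with $\int u^2=1$. If $\int u^2=a\in(0,1]$, then
\begin{equation}\label{mass}
\cW(g,u,\tau)\ge a\,\cW(g,u/\sqrt a,\tau).
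\end{equation}
In particular, $\nu$ is the least of its values on the components. We use the following results of Perelman \cite[\S\S3--4]{P}.

\hd{Lemma 2.3.}\emph{Let $M$ be closed.\\
(i) Along a Ricci flow, let $\tau'=-1$ and let $u^2=e^{-\varphi}$ solve the conjugate heat equation. Then $\frac d{dt}\cW=2\tau\int|\mathcal E|^2u^2$, where $\mathcal E=\Ric+\nabla^2\varphi-g/(2\tau)$.\\
(ii) If $\nu(g)\ge-1$ and $|R|\le r^{-2}$ on a ball of radius $r$, then the ball has volume at least $r^n/C(n)$.\\
(iii) If $M$ is connected, $s>0$ and $\nu(g)<0$, then $\nu(g)$ is attained at some $\tau>0$ and some smooth $u>0$.}

\section*{3. A pinching estimate for the Ricci flow}

From now on $n$ is large. In this section and the next, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in all other data.

Put $\rho=0.93$. Let $\mathcal T$ be the set of curvature tensors $T$ such that
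$$T[A]\le|A|^2\ \text{ for all symmetric }A,\qquad |W(T)|\le\rho.$$
This set is convex and contains a neighborhood of $0$. It is compact, since the first condition gives $|T_{ijij}|\le1$ in every orthonormal frame. Define
$$\cN(R)=\max_{T\in\mathcal T}2\langle T,R\rangle,\qquad \kappa(R)=\frac{\cN(R)}s\quad(s>0).$$
We call a maximizing $T$ \emph{optimal} for $R$. The function $\cN$ is convex, $O(n)$-invariant and comparable with $|R|$. By definition,
\begin{equation}\label{gauss}
\cN\Big(\sum A_\alpha\wedge A_\alpha\Big)\le\sum|A_\alpha|^2.
\end{equation}

A \emph{cylinder tensor of index $j$} is a positive multiple of $\pi\wedge\pi$, where $\pi$ is an orthogonal projection of rank $n-j$. For $j<n/2$ the tensor $\pi\wedge\pi/(n-j-1)$ lies in $\mathcal T$. Together with (\ref{gauss}), this shows that such a cylinder tensor has
$$\kappa=\kappa_j:=\frac1{n-j-1}.$$
Taking $j=0$, we also see that $\kappa\ge\kappa_0$ whenever $s>0$.

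\hd{Theorem 3.1.}\emph{Suppose that $s>0$ and $\kappa<2/(n-2)$. Then the upper semicontinuous function
$$\cP(R):=\max_{T\ \mathrm{optimal}}2\langle T,Q(R)\rangle-\kappa|\Ric|^2$$
is nonpositive, and it vanishes only at cylinder tensors.}

\hd{Proof.}\emph{Step 1: decomposition.} Let $T$ be optimal and $W=W(T)$. The Lagrange multiplier theorem for convex programs gives
$$R=R_h+\frac d{2\rho^2}W,\qquad R_h=\sum A_\alpha\wedge A_\alpha,\qquad \mathring TA_\alpha=A_\alpha,$$
where $d\ge0$, and $d=0$ unless $|W|=\rho$. Let $\phi_\alpha$ be the trace-free part of $A_\alpha$. After an orthogonal change of the $A_\alpha$, we have $A_1=\lambda\,\id+\phi_1$ with $\lambda\ge0$, and $A_\alpha=\phi_\alpha$ for $\alpha\ge2$. Put
$$\Sigma=\sum A_\alpha^2,\quad S=\tr\Sigma,\quad a=|\phi_1|^2,\quad b=\sum_{\alpha\ge2}|\phi_\alpha|^2,\quad e=n\lambda^2-a-b.$$
Then $\cN=S+d$, $\Ric=n\lambda A_1-\Sigma$ and $s=n^2\lambda^2-S$. The hypothesis becomes
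\begin{equation}\label{ed}
ne>(n-2)d\ge0.
\end{equation}
In particular $|\Sigma|\le S\le2n\lambda^2$. It follows that
\begin{equation}\label{ricsize}
|\Ric|^2/s=(1+o(1))(n\lambda^2+a),\qquad n|Z|^2\le(1+o(1))s^2.
\end{equation}

\emph{Step 2: the Ricci part of $T$.} Write $T=W+2U\wedge\id$. For trace-free matrices $X,Y$ we have
\begin{equation}\label{TW}
|T[X,Y]-W[X,Y]|\le2|U||X||Y|.
\end{equation}
The form $q(X)=|X|^2-T[X]$ is nonnegative on symmetric matrices. On trace-free ones it is at most $\Lambda|X|^2$, where $\Lambda=3+2|U|$. Since $A_1$ lies in its kernel, $\lambda^2q(\id)=q(\phi_1)\le\Lambda n\lambda^2$. So $q$ has operator norm at most $2\Lambda$, and
$$(n-2)|U|\le|\Ric(T)|=|\mathring T\,\id|\le(7+4|U|)\sqrt n.$$
Therefore $|U|=o(1)$.

\emph{Step 3: commutators.} Let $B$ be symmetric and trace-free with $\mathring TB=B$. Let $\phi$ be symmetric and trace-free, and put $K=\frac12[\phi,B]$. We claim that
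\begin{equation}\label{comm}
3|K|^2+3T[K]\le|\phi|^2|B|^2-\langle\phi,B\rangle^2.
\end{equation}
We may assume that $\phi\perp B$, $|\phi|=|B|=1$ and $B=\mathrm{diag}(b_i)$. For $i\ne j$ put $x_{ij}=\frac14(b_i-b_j)^2$ and $y_{ij}=\frac14(b_i+b_j)^2$. Then
$$K_{ij}^2=\phi_{ij}^2x_{ij},\qquad b_ib_j=y_{ij}-x_{ij},\qquad \tr B^4\ge2x_{ij}^2+12x_{ij}y_{ij}.$$
Since $|K|^4\le\sum\phi_{ij}^2x_{ij}^2$, we obtain
\begin{align*}
4\big|3E_K+\tfrac32B\wedge B\big|^2&\le9|K|^4+18\sum K_{ij}^2b_ib_j+\tfrac92(1-\tr B^4)\\
&\le9|K|^4+\tfrac92-27\sum\phi_{ij}^2x_{ij}^2\ \le\ \tfrac92-18|K|^4.
\end{align*}
Pairing with $W$ and using Cauchy's inequality gives
$$3|K|^2+3W[K]+\tfrac32W[B]\le3|K|^2+\rho\sqrt{\tfrac92-18|K|^4}\le\sqrt{\tfrac92(\tfrac12+\rho^2)}<2.48.$$
As $T[B]=1$, Step 2 gives $3|K|^2+3T[K]\le0.98+o(1)$. This proves (\ref{comm}).

\emph{Step 4: the term $Q(R_h)$.} Let $P_{\alpha\beta}$ and $K_{\alpha\beta}$ be the symmetric and skew parts of $A_\alpha A_\beta$. Then $\tr(A_\alpha A_\beta A_\alpha A_\beta)=|P_{\alpha\beta}|^2-|K_{\alpha\beta}|^2$, and $\sum(|P_{\alpha\beta}|^2+|K_{\alpha\beta}|^2)=|\Sigma|^2$. By (\ref{QAB}), the bound $T[P]\le|P|^2$ and (\ref{comm}),
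\begin{align*}
2\langle T,Q(R_h)\rangle&\le\sum_{\alpha,\beta}\big(\langle A_\alpha,A_\beta\rangle^2+3|K_{\alpha\beta}|^2+3T[K_{\alpha\beta}]\big)-|\Sigma|^2\\
&\le|A_1|^4+2ab+b^2-|\Sigma|^2=S|A_1|^2-|\Sigma|^2-be.
\end{align*}
Put $D=\Sigma-\frac S{n\lambda}A_1$. Expanding both sides shows that
$$\frac Ss|\Ric|^2+|\Sigma|^2=S|A_1|^2+\frac{n^2\lambda^2}s|D|^2.$$
Hence
\begin{equation}\label{Qh}
2\langle T,Q(R_h)\rangle\le\frac Ss|\Ric|^2-|D|^2-be.
\end{equation}

\emph{Step 5: the terms containing $d$.} Let $A=l\,\id+\phi$ be any of the $A_\alpha$. Then $A\wedge A=\phi\wedge\phi+(2l\phi+l^2\id)\wedge\id$ and $l\,\Ric(T)=A-\mathring T\phi$. We apply (\ref{ric}) twice, and then Step 2 and Lemma 2.1:
\begin{align*}
4\langle T,Q(W,A\wedge A)\rangle&=2\langle\mathring W\phi,A-\mathring T\phi\rangle+2Q(W)[\phi]-2W[\phi^2,U]\\
&=2W[\phi]+2\big(Q(W)[\phi]-|\mathring W\phi|^2\big)+o(1)|\phi|^2\\
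&\le(1+2\rho^2+o(1))|\phi|^2.
\end{align*}
The last line uses $2w-w^2\le1$ for $w=W[\phi]/|\phi|^2$. Since $Q(W)$ is a Weyl tensor, Lemma 2.2 gives $\langle T,Q(W)\rangle\le1.85\rho^3$. Now $1+1/(2\rho^2)<1.6$ and $1.85/(2\rho)<0.995$. So the terms containing $d$ contribute at most $1.6\,d(a+b)+0.995\,d^2$ to $2\langle T,Q(R)\rangle$.

Combining this with (\ref{Qh}), (\ref{ricsize}) and then (\ref{ed}), we find for large $n$ that
\begin{align*}
2\langle T,Q(R)\rangle-\kappa|\Ric|^2&\le-|D|^2-be+d\big(0.6b-0.4a+0.995d-e+o(1)(a+b+e)\big)\\
&\le-|D|^2-0.2\,be-0.004\,de.
\end{align*}
If the right side vanishes, then $b=d=0$ and $A_1^2$ is a multiple of $A_1$. In that case $R$ is a cylinder tensor.\hfill$\Box$\medskip

In the next two lemmas we consider Ricci flows with $s>0$ and $\kappa<2/(n-2)$. Put $\hat R=R/s$ and $\cL=\square-2\langle\nabla\log s,\nabla\,\cdot\,\rangle$. Then
\begin{equation}\label{hat}
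\cL\hat R=2s\big(Q(\hat R)-|\Ric(\hat R)|^2\hat R\big),\qquad \cL\log s\le2s.
\end{equation}

\hd{Lemma 3.1.}\emph{We have $\cL\kappa\le2s\,\cP(\hat R)\le0$, in the sense that at each point this holds for a smooth function touching $\kappa$ from below. If $\Omega$ is open and connected, and $\kappa$ attains its maximum over $\Omega\times(t_0,t_1]$ at time $t_1$, then the flow on this set is locally a shrinking cylinder $\R^j\times S^{n-j}$.}

\hd{Proof.}Extend an optimal $T$ by radial parallel transport, and constantly in time. The function $2\langle T,\hat R\rangle$ touches $\kappa$ from below, and the inequality follows from (\ref{hat}).

Under the second hypothesis, $\kappa$ is constant by the strong maximum principle. Hence $\cP=0$, and $R$ is everywhere a cylinder tensor of one index $j$. Then $|\hat R|^2$ is constant and $\cL\hat R=0$, so $\nabla\hat R=0$. The contracted Bianchi identity now reads $\frac12\nabla s=\pi(\nabla s)/(n-j)$. Thus $\nabla s=0$ and $R$ is parallel.\hfill$\Box$

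\hd{Lemma 3.2.}\emph{There is a smooth invariant function $w(R)$, homogeneous of degree $3/2$ and comparable with $s^{3/2}$, with the following property. If $K_1$, then $\Lambda$, and then $K_2$ are sufficiently large, the inequalities
\begin{equation}\label{der}
|\nabla R|\le K_1w,\qquad s^{-4}|\nabla^2R|^2+\Lambda s^{-3}|\nabla R|^2\le K_2
\end{equation}
are preserved on closed manifolds.}

\hd{Proof.}Following Huisken \cite{Hu}, use the contracted Bianchi identity to write $\nabla Z=E+E'$ with $E'\perp E$, where
$$E_{ijk}=\frac{n-2}{2(n-1)(n+2)}\Big(g_{ij}\nabla_ks+g_{ik}\nabla_js-\frac2ng_{jk}\nabla_is\Big).$$
We have $2n|E|^2=(1+o(1))|\nabla s|^2$. By (\ref{ricsize}), $n\langle E,\nabla s\otimes Z\rangle/s=o(1)|\nabla s|^2$.

For a function $F$ of the curvature write $F''=\sum_iD^2F(\nabla_iR,\nabla_iR)$. For $F=s^{-1/2}|Z|^2$ this gives
$$s^{1/2}F''=2|\nabla Z|^2-\frac2s\langle\nabla Z,\nabla s\otimes Z\rangle+\frac{3|Z|^2|\nabla s|^2}{4s^2}\ge\frac{1+o(1)}n|\nabla s|^2+\frac23|E'|^2.$$
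In the same way $(s^{-1/2}|W(R)|^2)''\ge\frac23s^{-1/2}|\nabla W(R)|^2$. Also $(s^{3/2})''=\frac34s^{-1/2}|\nabla s|^2$. Put
$$w=s^{3/2}-\tfrac78\,n\,s^{-1/2}|Z|^2-\varepsilon_0s^{-1/2}|W(R)|^2.$$
By (\ref{ricsize}), $w$ is comparable with $s^{3/2}$ if $\varepsilon_0=\varepsilon_0(n)>0$ is small. The inequalities above give
$$\square w\ge C^{-1}s^{-1/2}|\nabla R|^2-Cs^{5/2},\qquad C=C(n).$$
On the other hand, $\square|\nabla R|\le Cs|\nabla R|$ where $\nabla R\ne0$. So $|\nabla R|/w$ decreases at any sufficiently large spatial maximum. This proves the first bound.

Let $F_l=s^{-l-2}|\nabla^lR|^2$. Since $F_1$ is bounded, the standard evolution inequalities for $|\nabla^lR|^2$ give $\square F_l\le s(-F_{l+1}+C+CF_l)$ for $l=1,2$. For large $\Lambda$ we get $\square(F_2+\Lambda F_1)\le s(C'-F_2)$, and the second bound follows.\hfill$\Box$

\section*{4. The entropy of a pinched submanifold}

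As $m\to\infty$, the entropy of the round $\R P^m$ tends to $-0.846\ldots$, and we need a lower bound above this value. Brendle's inequality \cite{B3} gives only $-1-o(1)$. We improve it by keeping a term that his proof discards.

\hd{Theorem 4.1.}\emph{For large $n$, every closed Euclidean submanifold with $S<2nH^2$ has $\nu\ge-0.7$.}

\hd{Proof.}We may assume that $M\subset\R^N$ is connected and $\nu<0$. By Lemma 2.3 and scaling, $\nu$ is attained at some $u$ with $\tau=1$. Put $f=u^2=e^{-\varphi}$, and write $\E$ for integration against $f$. Let $\vec H=\tr h$ and $x=2|\vec H|^2/n$, so that $S\le x$.

\emph{Step 1: concentration.} Varying $\tau$ gives $\E(|\nabla\varphi|^2+s)=n/2$. Since $S\le2s/(n-2)$, it follows that $\E S\le2$. The second variation in $u$ gives the Poincar\'e inequality
$$\E(v-\E v)^2\le2\,\E|\nabla v|^2.$$
Translate so that the position vector $X$ has $\E X=0$. Then $\E|X|^2\le2n$, and $|X|$ has variance at most $2$. The vector $Y=\vec H-\nabla\varphi$ satisfies $\E|Y|^2=n/2+\E S$, and integration by parts gives $\E\langle X,Y\rangle=-n$. Therefore $\E|Y+X/2|^2\le2$. Consequently $|\vec H|\le|Y|\le\sqrt{n/2}+\xi$ for a function $\xi\ge0$ with $\E\xi^2\le5$. Hence
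\begin{equation}\label{tail}
\E(x-1)_+=o(1).
\end{equation}

\emph{Step 2: the Alexandrov--Bakelman--Pucci argument.} Let $\omega(z)=(1+z/n)_+^n\,e^{-z}$. The functions $t\mapsto\omega(\sqrt n\,t)$ are monotone on each side of $0$ and converge to $e^{-t^2/2}$ on compact sets. So they converge uniformly on $\R$, with error $\varepsilon_n=o(1)$. The average of $\omega$ under any Gaussian law of variance $nx$ is therefore at most
$$e^{-\Gamma}:=(1+x)^{-1/2}+\varepsilon_n.$$
Choose the constant $\alpha$ for which the equation
$$f^{-1}\mathrm{div}(f\nabla v)=-\varphi-|\nabla\varphi|^2-|\vec H|^2+\Gamma+\alpha$$
has a solution $v$. Then $\Delta v\le-\varphi+\frac14|\nabla v|^2-|\vec H|^2+\Gamma+\alpha$.

Given $\zeta\in\R^N$, minimize $v-\langle\zeta,X\rangle$. At the minimum, $\zeta=\nabla v+y$ with $y$ normal and $\nabla^2v-\langle h,y\rangle\ge0$. At such a point the map $y\mapsto\nabla v+y$ of the normal bundle has Jacobian
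$$\det(\nabla^2v-\langle h,y\rangle)\le e^z\omega(z),\qquad z=\Delta v-\langle\vec H,y\rangle-n.$$
Applying the area formula to the density $(4\pi)^{-N/2}e^{-|\zeta|^2/4}$, we get
$$1\le(4\pi)^{-N/2}e^{\alpha-n}\int_Mfe^{\Gamma}\int_{T^\perp M}e^{-|y+2\vec H|^2/4}\omega(z)\,dy\le(4\pi)^{-n/2}e^{\alpha-n}.$$
Here we used that in each normal space $z$ is Gaussian with variance $2|\vec H|^2=nx$. Since $\alpha=\E(\varphi+|\nabla\varphi|^2+s+S-\Gamma)$, we conclude that $\nu\ge\E(\Gamma-x)$.

The function $\frac12\log(1+x)-x$ is decreasing, and $\Gamma$ is increasing in $x$. So $\Gamma-x\ge\frac12\log2-1-(x-1)_+-o(1)$. By (\ref{tail}),
$$\nu\ge\tfrac12\log2-1-o(1)=-0.653\ldots-o(1).\eqno\Box$$

\section*{5. Ricci flow with surgery}

\hd{Theorem 5.1.}\emph{Let $n$ be large and $0<k\le n/2$. A closed Riemannian manifold $(M^n,g_0)$ with $s>0$, $\kappa<1/(n-k-1)$ and $\nu(g_0)\ge-0.7$ bounds a handlebody of index less than $k$.}\medskip

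We fix $n$ and $g_0$, and scale so that $s\ge1$. Let $J$ be the largest integer less than $k$. Choose $\bar\kappa$ with
$$\max\{\kappa_J,\max_M\kappa\}<\bar\kappa<1/(n-k-1).$$
Below, $0\le j\le J$ and $m=n-j>n/2$.

\hd{Surgery on a neck.}Let $L$ be a large integer and let $\delta>0$ be small. A \emph{$j$-neck} is an embedded copy of $\{x\in\R^j:|x|<3L\}\times S^m$ on which the metric, after scaling, is $\delta$-close in $C^4$ to the unit cylinder metric $g_{\rm cyl}$. Its \emph{centers} are the points with $x=0$. A $0$-neck is a spherical component, and surgery on it means discarding it.

For $j\ge1$, fix a smooth function $\psi$ with $\psi=0$ for $z\le0$, $\psi=e^{-1/z}$ for small $z>0$, and $0<\psi''\le2$ for all $z>0$. Put $z=L-|x|$ and consider the closed hypersurface
$$Y_L=\{(x,y)\in\R^j\times\R^{m+1}:\ |y|^2=1-\psi(z)-\psi(|x|-3L)\}.$$
Where $|x|<3L$ and $y\ne0$, we identify $Y_L$ with part of the cylinder by $(x,y/|y|)$. Its metric there is
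$$g_L=g_{\rm cyl}-\psi\,g_{S^m}+\frac{\psi'^2}{4(1-\psi)}\,dz^2.$$
Let $z_0>0$ be small. Let $\chi(z)$ be a cutoff that equals $1$ for $z\le z_0/2$ and $0$ for $z\ge z_0$. Surgery removes the part $\{z>z_0\}$ of the neck, glues in the part $\{z>z_0\}$ of $Y_L$, and replaces the scaled metric $g$ by
$$\tilde g=g_L+\chi(z)(g-g_{\rm cyl}).$$
Nothing changes where $z\le0$. If the new manifold bounds a handlebody, then the old one bounds the same handlebody with a $j$-handle attached. This also holds for $j=0$.

\hd{Lemma 5.1.}\emph{There are $z_0,c_1,C_1>0$, depending only on $n$, such that for all large $L$ and small $\delta$ the following hold on the modified neck, in the scaled metric.\\
(i) Where $0<z\le z_0/2$, we have $\tilde\kappa\le\kappa-c_1\psi''$ and $0\le\log(\tilde s/s)\le C_1\psi''\le\frac1{10}$.\\
(ii) Where $z\ge z_0/2$, we have $\tilde\kappa\le\kappa_j-c_1$, and $\tilde s$ exceeds all values of $s$ on the old neck.\\
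(iii) $\tilde s+|\nabla\tilde R|+|\nabla^2\tilde R|\le C_1$.\\
(iv) If $u$ is supported in the modified neck and $\int u^2\le1$, then $\cW(\tilde g,u,\tau)\ge(c_1\tau-0.75)\int u^2$ for all $\tau>0$.}

\hd{Proof.}As $L\to\infty$ and $\delta\to0$, the modified neck converges locally in $C^4$ to the model $\R^{j-1}\times\{|y|^2+\psi(z)=1\}$. This gives (iii).

Where $z>0$, the nonzero principal curvatures of the model are $b=2(4-4\psi+\psi'^2)^{-1/2}$, with multiplicity $m$, and one more, $a$. Since $0<\psi''\le2$, we have $b\ge1$ and $0<a\le b$. Therefore $s>m(m-1)$ and $(a+mb)^2>m(a^2+mb^2)$. By (\ref{gauss}), $\kappa<\kappa_j$ there. This proves (ii) for any fixed $z_0$.

For (i), note that $\psi$, $\psi'$ and the first two derivatives of $\psi'^2$ are $o(\psi'')$ as $z\to0$. So in orthonormal frames $\tilde R=R+\psi''X$. Here $R$ is as close to $R_0=\pi\wedge\pi$, and $X$ is as close to $X_0=dz^2\wedge\pi$, as we wish, provided that $z_0$, $\delta$ and $1/L$ are small. The bounds for $\tilde s/s$ follow. Next, $R_0+X_0=A\wedge A$ with $A=\pi+\frac12dz^2$, so $\kappa(R_0+X_0)<\kappa_j$. The convex function
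$$t\mapsto\cN(R+tX)-\kappa(R)\,s(R+tX)$$
thus vanishes at $t=0$ and is uniformly negative at $t=1$. Evaluating it at $t=\psi''$ proves (i).

Since $m>n/2$, the hypersurface $Y_L$ satisfies $S<2nH^2$ for large $L$. By Theorem 4.1, $\nu(g_L)\ge-0.7$. Write $dv_{\tilde g}=\varrho\,dv_{g_L}$ and $u'=\sqrt\varrho\,u$. Given $\gamma>0$, for small $c_1$ and $\delta$ we have $|\log\varrho|\le\gamma$ and
$$\varrho\,\big(4|\nabla u|^2_{\tilde g}+(\tilde s-c_1)u^2\big)\ge(1-\gamma)\big(4|\nabla u'|^2_{g_L}+s(g_L)u'^2\big).$$
Hence
$$\cW(\tilde g,u,\tau)\ge\cW(g_L,u',(1-\gamma)\tau)+\big(c_1\tau-\gamma+\tfrac n2\log(1-\gamma)\big)\int u^2.$$
For small $\gamma$, this and (\ref{mass}) give (iv).\hfill$\Box$

\hd{Admissible flows.}Choose the constants in (\ref{der}) so that both inequalities hold for $g_0$ and, by Lemma 5.1(iii), on every modified neck. They then persist through Ricci flow and surgery as long as $\kappa\le\bar\kappa$. Consequently
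\begin{equation}\label{K}
|\nabla s|\le Ks^{3/2},\qquad|\partial_ts|+|\Delta s|\le Ks^2,\qquad|\partial_t\kappa|\le Ks,
\end{equation}
where the last inequality is a Lipschitz bound. The constant $K$, like all constants $C$ below, depends only on $n$ and $g_0$. Put $\beta=1/(100K)$.

Let $\sigma>0$ be small. By Theorem 3.1 there is an $\omega_\sigma>0$ such that $\cP\le-\omega_\sigma$ on the compact set
$$\{R:\ s=1,\ \kappa\le\bar\kappa,\ |\kappa-\kappa_j|\ge\sigma\text{ for }0\le j\le J\}.$$
Choose numbers $1=s_{J+1}<s_J<\dots<s_0$ whose pairwise ratios are irrational. Define a continuous function $\Phi$ on $[1,\infty)$ by
$$\Phi(1)=\bar\kappa,\qquad\Phi(s_j)=\kappa_j+\sigma,\qquad\Phi(2s_j)=\kappa_j-\sigma\qquad(0\le j\le J).$$
It is affine in $\log s$ between these points and constant beyond $2s_0$. We take the ratios $s_j/s_{j+1}\ge1/\sigma$ so large that $|d\Phi/d\log s|<\min\{\sigma,\omega_\sigma\}$ outside the intervals $[s_j,2s_j]$. Then $|d\Phi/d\log s|\le3\sigma$ everywhere.

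The \emph{$j$-times} are the positive multiples of $\beta/s_j$. No time is a $j$-time for two values of $j$. A piecewise smooth Ricci flow starting from $g_0$ is \emph{admissible} if it satisfies two conditions.
\begin{itemize}
\item It is interrupted only at $j$-times, by surgery on finitely many disjoint $j$-necks, each having a center with $s\in[s_j/4,4s_j]$.
\item The inequality $\kappa\le\Phi(s)$ holds throughout.
\end{itemize}
On a $j$-neck used for surgery we have $s\in[s_j/8,8s_j]$. On the modified neck we have $s\in[s_j/8,Cs_j]$. For small $\sigma$, these ranges are far apart for different $j$.

\hd{Lemma 5.2.}\emph{If $L$ is large and $\delta$ is small, depending only on $n$ and $g_0$, then every admissible flow with small $\sigma$ has $\nu\ge-0.8$ at all times.}

\hd{Proof.}The number of surgery times is not bounded as $\sigma\to0$. We therefore build up a small reserve between surgeries and spend it at each surgery.

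Let $\zeta:\R\to[0,1]$ be a cutoff that equals $1$ on $[\frac18,8]$ and is supported in $[\frac1{16},16]$. Let $\vartheta_j(t)$ be the fractional part of $s_jt/\beta$. For a small $\varepsilon>0$ put
$$V=\varepsilon\sum_{j=1}^Js_j\,\vartheta_j(t)\,\zeta(s/s_j).$$
By (\ref{K}), between surgery times we have
\begin{equation}\label{V}
\square V\le C\varepsilon\sum_js_j^2\,\mathbf 1_{\{s\ge s_j/16\}}.
\end{equation}
Fix a final time $t_*$ and a number $\tau_*>0$. Put $\tau=\tau_*+t_*-t$ and
$$\cW_V(u)=\cW(g(t),u,\tau)-\tau\int Vu^2,\qquad\mu(t)=\inf_{\int u^2=1}\cW_V(u).$$
Then $\mu(0)\ge-0.7$. Since $V\ge0$, it suffices to show that $\mu(t_*)\ge-0.8$.

\emph{Between surgery times.} Let $u^2=e^{-\varphi}$ be a conjugate heat solution of mass one. The Einstein tensor $G=\frac s2g-\Ric$ is divergence free. By (\ref{ricsize}) it is positive definite, and $\langle G,\Ric\rangle\ge s^2/4$. Let $\xi=\min\{1,s/s_j\}^\gamma$ with $\gamma>0$. Integration by parts and (\ref{K}) give
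$$\int\xi\langle G,\nabla^2\varphi\rangle u^2=\int\big(\xi G(\nabla\varphi,\nabla\varphi)-G(\nabla\xi,\nabla\varphi)\big)u^2\ge-C\gamma^2\int\xi s^2u^2.$$
Fix $\gamma$ with $C\gamma^2\le\frac18$. Pairing $\mathcal E$ with $\xi G$, we obtain
$$\int\xi s^2u^2\le C\int\xi s\,(|\mathcal E|+\tau^{-1})\,u^2.$$
The term $C\xi s/\tau$ can be absorbed on the left except where $s\le2C/\tau$, and there $\xi\le(2C/(\tau s_j))^\gamma$. Together with the trivial bound for $\tau s_j\le1$, this yields
$$s_j^2\int_{\{s\ge s_j/16\}}u^2\le C\int|\mathcal E|^2u^2+C\tau^{-2}\min\{(\tau s_j)^2,(\tau s_j)^{-\gamma}\}.$$
By Lemma 2.3(i) and (\ref{V}), for small $\varepsilon$,
$$\frac d{dt}\cW_V\ge2\tau\int|\mathcal E|^2u^2-\tau\int(\square V)u^2\ge-\frac{C\varepsilon}\tau\sum_j\min\{(\tau s_j)^2,(\tau s_j)^{-\gamma}\}.$$
The integral of the right side over $0<\tau<\infty$ does not depend on the $s_j$. So the total loss in $\mu$ over all smooth intervals is at most $C\varepsilon$. We fix $\varepsilon$ so that this is at most $0.02$ and $\varepsilon\le c_1/(8n^2)$.

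\emph{At a $j$-time.} Discarding components does not lower $\mu$, so let $j\ge1$. Let $\Omega$ be the union of the modified necks, and let $u$ have mass one on the new manifold. For some integer $l\in[L,2L)$, the shells $\{l\le|x|\le l+1\}$ of these necks carry total mass at most $L^{-1}\int_\Omega u^2$. Choose $\chi_1^2+\chi_2^2=1$, with $\chi_2=1$ on the parts $\{|x|\le l\}$ of the necks and $\chi_2=0$ outside the parts $\{|x|\le l+1\}$. We may assume $|\nabla\chi_i|^2\le Cs_j$. Put $u_i=\chi_iu$. Expanding the gradient and logarithmic terms gives
$$\cW_V(u)\ge\cW_V(u_1)+\cW_V(u_2)-\frac CL(1+\tau s_j)\int_\Omega u^2.$$
The function $u_1$ is supported where the metric is unchanged. At this time $V$ does not increase there, and on the necks it drops from $\varepsilon s_j$ to $0$. By (\ref{mass}),
$$\cW_V(u_1)\ge\mu(t^-)\int u_1^2+\varepsilon\tau s_j\int_\Omega u_1^2.$$
Lemma 5.1(iv), applied on each neck, gives $\cW_V(u_2)\ge(\varepsilon\tau s_j-0.75)\int u_2^2$. Therefore
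$$\cW_V(u)\ge\min\{\mu(t^-),-0.75\}+\Big(\varepsilon\tau s_j-\frac CL(1+\tau s_j)\Big)\int_\Omega u^2.$$
Take $L\ge2C/\varepsilon$. The last term is then nonnegative if $\tau s_j\ge1$, and it is at least $-2C/L$ otherwise. For each $j$, at most $1+1/\beta$ of the $j$-times have $\tau s_j<1$. For large $L$ these losses total at most $0.02$. Hence $\mu(t_*)\ge-0.79$.\hfill$\Box$\medskip

We now fix $L$ and $\delta$. In the next lemma, the numbers $s_j$ depend on $i$, and the metric at time $t_i$ is the one before any surgery at that time.

\hd{Lemma 5.3.}\emph{Consider admissible flows on $[0,t_i]$ with $\sigma_i\to0$, and points $x_i$ with
$$s(x_i,t_i)\in[s_j/4,4s_j],\qquad\kappa(x_i,t_i)\to\kappa_j.$$
Let $t_i'$ be the last $j$-time strictly before $t_i$, or $0$ if there is none. Assume that $\liminf s_j(t_i-t_i')>0$, and rescale the flows by $s_j$. Then, for each $D$ and large $i$, no point of $B(x_i,D)\times[t_i-D,t_i]$ is altered by surgery. A subsequence converges smoothly, in the pointed sense, to a shrinking round cylinder $\R^j\times S^m$.}

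\hd{Proof.}We pass to subsequences freely. By (\ref{K}), $s$ is bounded above and below on a ball of definite radius about $x_i$, throughout $[t_i',t_i]$. Surgeries of other indices alter only points whose rescaled curvature tends to $0$ or $\infty$, so they do not affect this region. Lemmas 5.2 and 2.3(ii), Shi's estimates and Hamilton's compactness theorem give a smooth local limit at times later than $t_i'$. On it $\kappa\le\kappa_j$, with equality at the base point. By Lemma 3.1 it is locally a shrinking cylinder.

Thus $\kappa\to\kappa_j$ and $s/s(x_i)\to1$ on the ball of half the radius at time $t_i$. We may repeat the argument at any sequence of points in that ball, with the same radius. After finitely many steps it covers any ball of bounded radius about $x_i$.

By (\ref{K}), we also have $\kappa\to\kappa_j$ on bounded balls just after time $t_i'$. Every point altered at time $t_i'$ lies within a bounded distance of a point with $\kappa\le\kappa_j-c_1$, by Lemma 5.1(ii). So for large $i$ these balls contain no altered points, and they are also balls of the manifold before surgery. Moreover $t_i'>0$, because $s_j\to\infty$. We can now repeat the argument on the preceding interval of length $\beta$, and so on. We obtain a complete ancient limit $(\R^j\times S^m)/\Gamma$. It satisfies $\cW\ge-0.8$ for functions of mass one.

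It remains to show that $\Gamma$ is trivial. At the time when $S^m$ has squared radius $2(m-1)\tau$, let $f$ be the probability density on $\R^j\times S^m$ proportional to $e^{-|x|^2/4\tau}$. Its entropy is
$$\Theta_m=\log\Big[\Big(\frac{m-1}{2\pi e}\Big)^{m/2}\mathrm{Vol}(S^m)\Big],$$
which tends to $\frac12\log(2/e)$ as $m\to\infty$. Let $\bar f=\sum_{\gamma\in\Gamma}f\circ\gamma$ be the push-forward of $f$. By Cauchy's inequality, pushing forward does not increase the gradient term of $\cW$. If $\Gamma$ contains an element $\gamma\ne1$, then $\bar f\ge2\sqrt{f\cdot f\circ\gamma}$, and so
$$\int\bar f\log\bar f\ge\int f\log f+\log2-\frac{|\gamma(0)|^2}{8\tau}.$$
Here $\gamma(0)$ refers to the action on $\R^j$. Cutting off $\sqrt{\bar f}$ and letting $\tau\to\infty$, we get $-0.8\le\Theta_m-\log2$. For large $n$ the right side is less than $-0.84$. This contradiction proves the lemma.\hfill$\Box$

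\hd{Proof of Theorem 5.1.}By Lemma 5.3 there is an $\eta>0$ with the following property for all small $\sigma$. At each $j$-time of an admissible flow, every point of
$$\mathcal Z_j=\{s_j/4\le s\le4s_j,\ \kappa\ge\kappa_j-\eta\}$$
is a center of a $j$-neck.

We run the Ricci flow from $g_0$. At each $j$-time we perform surgery on a maximal disjoint family of $j$-necks with centers in $\mathcal Z_j$. The family is finite, since each neck has a definite volume. By maximality,
\begin{equation}\label{hole}
\text{each point of $\mathcal Z_j$ lies within distance $CLs_j^{-1/2}$ of a removed point.}
\end{equation}

We claim that for small $\sigma$ the strict inequality $\kappa<\Phi(s)$ holds at all times. Since $|d\Phi/d\log s|\le3\sigma$, it holds initially, and it is preserved by surgery by Lemma 5.1(i) and (ii). Suppose that for a sequence $\sigma_i\to0$ equality first occurs at $(x_i,t_i)$. If $s(x_i,t_i)$ lies in none of the intervals $[s_j,2s_j]$, then Lemma 3.1 and (\ref{hat}) give
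$$0\le\cL(\kappa-\Phi(s))\le2s\big(-\omega_{\sigma_i}+|d\Phi/d\log s|\big)<0$$
at that point. So, along a subsequence, $s(x_i,t_i)\in[s_j,2s_j]$ for a fixed $j$, and $\kappa(x_i,t_i)\to\kappa_j$.

Let $t_i'$ be as in Lemma 5.3. By (\ref{K}), $t_i'>0$. Suppose that $s_j(t_i-t_i')\to0$ along a subsequence. Then $\kappa(x_i)\to\kappa_j$ just after the surgery at time $t_i'$. By Lemma 5.1, the point $x_i$ existed before that surgery, with $\kappa$ no smaller and with $\log s$ different by at most $\frac1{10}$. In this case we replace $t_i$ by $t_i'$.

In either case Lemma 5.3 now applies at $(x_i,t_i)$. It shows that at the preceding $j$-time the point $x_i$ belonged to $\mathcal Z_j$, and that no point at bounded rescaled distance from it was removed. This contradicts (\ref{hole}) and proves the claim.

Fix such a $\sigma$. Since $\kappa\ge\kappa_0$, the claim gives $s<2s_0$. So the curvature is bounded, and the flow continues as long as the manifold is nonempty. Surgery does not lower $\min s$, and $\square s\ge2s^2/n$. Hence the manifold becomes empty before time $n/2$, after finitely many surgeries. Reversing these surgeries builds a handlebody with boundary $M$ and handles of index at most $J$.\hfill$\Box$

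\section*{6. Handlebodies and differentiable sphere theorems}

The converse direction adapts the bending construction of Gromov and Lawson \cite{GL}. See \cite{LM} for the version with positive mean curvature, and \cite{Ho} for intrinsic convex curvature conditions.

\hd{Lemma 6.1.}\emph{Let $0<k<n$. The boundary of a handlebody $Y^{n+1}$ of index less than $k$ can be embedded in a Euclidean space with $S<n^2H^2/(n-k)$.}

\hd{Proof.}Embed $Y$ in some $\R^N$, with second fundamental form bounded by $C_0$. A hypersurface of $Y$ satisfies the required inequality in $\R^N$ if its shape operator $A$ satisfies
\begin{equation}\label{conv}
\Psi(A):=\tr A-\sqrt{n-k}\,|A|>\sqrt n\,C_0.
\end{equation}
The function $\Psi$ is homogeneous and superadditive. It is positive on projections of rank $n-j$ for $j<k$. So small geodesic spheres satisfy (\ref{conv}).

Suppose that the first few handles have been isotoped onto an interior domain $Y'$ whose boundary satisfies (\ref{conv}). Let $D^j$ be the core of the next handle. We may assume that near $\partial Y'$ it consists of normal geodesics. Let $t$ be the distance from $\partial Y'$, and let $r$ be the distance from a slight extension of $D^j$. Then $\langle\nabla r,\nabla t\rangle=O(r)$ and $\nabla^2r=\pi/r+O(1)$, where $\pi$ is a projection of rank $n-j$.

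Consider a unit speed curve with $r'=-\cos\theta$ and $t'=\sin\theta$, where $0\le\theta\le\pi/2$. The hypersurface on which $(r,t)$ lies on this curve has shape operator
$$A=A'+\frac{\sin\theta}r\,\pi+O(\sin\theta+t+|\theta'|),$$
where $A'$ is orthogonally conjugate to a shape operator of $\partial Y'$. So there is an $\varepsilon>0$ such that (\ref{conv}) holds whenever $r,t\le\varepsilon$ and $|\theta'|\le2\varepsilon(1+\sin\theta/r)$.

Start with $t=\theta=0$ at a small radius $r_1$, and bend slightly to make $\theta$ positive. Then follow $\theta'=\varepsilon\sin\theta/r$. Along this solution $r^\varepsilon\sin\theta$ is constant. So $\theta$ reaches $\pi/2$ at a radius $r_2\in(0,r_1)$ and a height $t\le C(\varepsilon)r_1$. Continue with the tube $r=r_2$ around $D^j$, and smooth the junctions. For small $r_1$ this attaches the handle and keeps (\ref{conv}).\hfill$\Box$

\hd{Proof of Theorem 1.1.}Suppose that $S<n^2H^2/(n-k)$. Then $s>(n-k-1)S\ge0$, and (\ref{gauss}) gives $\kappa<1/(n-k-1)$. Since $k\le n/2$, Theorem 4.1 gives $\nu\ge-0.7$. By Theorem 5.1, $M$ bounds a handlebody of index less than $k$. The converse is Lemma 6.1.\hfill$\Box$

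\hd{Proof of Theorem 1.2.}If $c>0$, regard $F^{n+p}(c)$ as a round sphere in Euclidean space. This replaces $S$ by $S+nc$ and $H^2$ by $H^2+c$. The hypothesis becomes that of Theorem 1.1 with $k=n/2$. So $M=\partial Y$, where the handles of $Y$ have index at most $J<n/2$.

Turning the handles upside down, we obtain $Y$ from a collar of $M$ by attaching handles of index at least $n+1-J\ge J+2$. Hence $\pi_i(M)\to\pi_i(Y)$ is onto for $i\le J+1$. If $M$ is a homotopy sphere, then $Y$ is $J$-connected and has the homotopy type of a $J$-dimensional complex. Thus $Y$ is contractible. By the $h$-cobordism theorem \cite{Sm}, $Y$ is a disc, and $M$ is diffeomorphic to $S^n$.\hfill$\Box$

\hd{Proof of Theorem 1.3.}By Theorem A, $M$ is a closed homotopy sphere. The square root in the definition of $\alpha$ is at least $nH^2$. Therefore
$$S<\alpha(n,H,c)\le nc+\frac{n^2H^2}{n-1}\le nc+2nH^2,$$
and Theorem 1.2 applies.\hfill$\Box$\medskip

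We finish with the examples that show how sharp the constants are.

\hd{Example 6.1.}(i) Let $k\le n/2$ be a positive integer. The boundary of a handlebody of index less than $k$ has no homology in degree $k$. The products $S^k(r)\times S^{n-k}(1)\subset\R^{n+2}$ have $S/(n^2H^2)\to1/(n-k)$ as $r\to\infty$. So the constant in Theorem 1.1 cannot be increased.

(ii) The minimal Clifford hypersurfaces $S^l(\sqrt{l/n})\times S^{n-l}(\sqrt{(n-l)/n})$ of the unit sphere have $H=0$ and $S=n=\alpha(n,0,1)$. So equality cannot be allowed in Theorem 1.3. For even $n$, the case $l=n/2$ shows the same for the first assertion of Theorem 1.2.

\hd{Example 6.2.}Let $n\equiv3\pmod4$ and $n\ge7$. Milnor's exotic sphere bounds the $E_8$ plumbing, whose handles have index $0$ and $(n+1)/2$ (see \cite{KM}). By Lemma 6.1, for every $\varepsilon>0$ it embeds in a Euclidean space with
$$S<\Big(\frac2{n-1}+\varepsilon\Big)n^2H^2.$$
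For $n\ge n_0$, Theorem 1.2 shows that it admits no immersion with $S<\frac2n\,n^2H^2$.

\end{document}
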